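\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\rem{\noindent\textbf{Remark: }}
\newcommand\T{\mathbb{T}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\E{\mathcal{E}}
\newcommand\dv{\operatorname{div}}
\newcommand\im{\operatorname{Im}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\title{Stability of analytic minimal foliations of the torus: the optimal arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We determine, in every dimension, the slopes $\alpha\in\R^d\setminus\Q^d$ for which Moser's stability theorem for minimal foliations of $\T^{d+1}$ holds in the analytic category. They are the slopes whose Brjuno sum $B(\alpha)$, formed with simultaneous rational approximations, is finite. If $B(\alpha)<\infty$, the foliation persists for every analytic elliptic integrand. If $B(\alpha)=\infty$, then for any given complex strip there are arbitrarily small real potentials with no foliation of slope $\alpha$ analytic in that strip. For an explicit trigonometric potential, the radius of convergence of the Lindstedt series is $\exp(-2B(\alpha)+O(1))$, uniformly in $\alpha$.

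\section{Introduction}

Let $\T=\R/2\pi\Z$ and $d\geq1$. We study the variational problem $\int F(x,u,u_x)\,dx$, where $F(x,u,p)$ is real analytic, $(x,u)\in\T^{d+1}$ and $p\in\R^d$. Its Euler equation is
\begin{equation}\label{euler}
\sum_{i=1}^d\partial_{x_i}\big[F_{p_i}(x,u,u_x)\big]=F_u(x,u,u_x).
\end{equation}
The main examples are the area of a graph in a Riemannian torus, and $F=\frac12|p|^2+\varepsilon V(x,u)$, which gives $\Delta u=\varepsilon V_u(x,u)$.

A \emph{hull function of slope} $\alpha\in\R^d$ is a function $U(x,\theta)=\theta+w(x,\theta)$, with $w$ real analytic on $\T^{d+1}$ and $U_\theta>0$, such that $u(x)=U(x,\alpha\cdot x+\beta)$ solves \eqref{euler} for every $\beta\in\R$. The graphs of these solutions foliate the torus, and they are minimizers when $F$ is convex in $p$. We say that $U$ has \emph{width} $s$ if $w$ extends holomorphically to $|\im x_i|<s$, $|\im\theta|<s$.

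Throughout, $\alpha\notin\Q^d$. The small divisors of the problem are the numbers $|m+k\alpha|^2$, $(m,k)\in\Z^d\times\Z$. Put
$$\|y\|=\min_{m\in\Z^d}|y-m|_\infty,\qquad \delta(t)=\min_{1\leq k\leq t}\|k\alpha\|,\qquad B(\alpha)=\int_1^\infty\log\frac1{\delta(t)}\,\frac{dt}{t^2}.$$
For $d=1$, $B(\alpha)$ differs from the classical Brjuno sum by a bounded amount.

\bigskip\noindent
Moser \cite{Mo86,Mo88} introduced minimal foliations and proved that they are stable under small perturbations of $F$ when the slope is Diophantine, that is, $\delta(t)\geq\gamma t^{-\tau}$. Bangert \cite{Ba} showed that large perturbations create gaps. Chierchia and Falcolini \cite{CF} proved that the Lindstedt series converges for semilinear analytic problems, and Nguyen \cite{Ng} recently extended Moser's theorem to arbitrary codimension. Both papers assume a Diophantine condition. For $d\geq2$ we know of no earlier result beyond Diophantine slopes, and the optimal condition was not known.

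\bigskip\noindent
For $d=1$ the foliation is an invariant torus of a time-periodic Lagrangian, and the Brjuno condition is known to be sufficient \cite{Ru01,Ge}. For the standard map, Davie \cite{Da} and Berretti and Gentile \cite{BG} proved that the Lindstedt series has radius $\exp(-2B(\alpha)+O(1))$, an analogue of Yoccoz's theorem on Siegel discs \cite{Yo}. These results concern complex values of the parameter. The necessity of the Brjuno condition for real perturbations is raised as a question in \cite{Ge,Bo}, and in \cite{MR} for minimal foliations of recurrence relations. For toral flows and maps with more frequencies, see \cite{CLGMM} and \cite{AC}; the latter shows that the usual Brjuno condition can be weakened there.

\bigskip\noindent
We prove three theorems. In the first one, $\nabla=\partial_x+\alpha\partial_\theta$.

\begin{thm}\label{suff}
Assume $B(\alpha)<\infty$. Let $U^*$ be a hull function of slope $\alpha$ for $F^*$, and assume that $F^*_{pp}$ is positive definite on $\Gamma=\{(x,U^*,\nabla U^*)\}$. Let $F^*$ be holomorphic and bounded on a complex neighbourhood $\mathcal D$ of $\Gamma$. There exist $s,\varepsilon_0,C>0$ such that every real $F$, holomorphic on $\mathcal D$ with $\sup_{\mathcal D}|F-F^*|<\varepsilon_0$, has a hull function $U$ of slope $\alpha$ and width $s$. On the strip of width $s$,
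$$|U-U^*|\leq C\sup_{\mathcal D}|F-F^*|.$$
The construction extends to complex $F$ and is holomorphic with respect to parameters.
\end{thm}

\begin{thm}\label{nec}
Assume $B(\alpha)=\infty$. For every $s>0$ there exist a real trigonometric polynomial $V$ and real numbers $\varepsilon_j\to0$ such that $\frac12|p|^2+\varepsilon_jV(x,u)$ has no hull function of slope $\alpha$ and width $s$.
\end{thm}

\begin{thm}\label{radius}
Let $\alpha\in[-\frac12,\frac12]^d$, $g(x)=\prod_{i=1}^d(2+\cos x_i)$, and let $\rho(\alpha)$ be the radius of convergence of the Lindstedt series of $\frac12|p|^2+\varepsilon g(x)\cos u$. There exists $C$, depending only on $d$, such that
$$e^{-2B(\alpha)-C}\leq\rho(\alpha)\leq e^{-2B(\alpha)+C}.$$
In particular $\rho(\alpha)=0$ if $B(\alpha)=\infty$.
\end{thm}

\noindent
Any slope is brought into $[-\frac12,\frac12]^d$ by a substitution $u\mapsto u-m\cdot x$ with $m\in\Z^d$. Hence $B(\alpha)<\infty$ is necessary and sufficient both for Moser's theorem in the analytic category and for the convergence of the Lindstedt series of all analytic potentials. Theorem \ref{suff} applies in particular to foliations by minimal hypersurfaces of nearly flat analytic tori.

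\bigskip
\rem Theorem \ref{nec} contradicts the conclusion of Theorem \ref{suff}, and it assumes no bound on the hull function that it excludes. We do not prove that the foliation acquires gaps, nor that a single potential excludes all widths at once.

\bigskip\noindent
The upper bound on $\rho$ comes from the terms of top degree in $\theta$, which all have the same phase because the divisors are squares. This idea belongs to the theory of the semi-standard map \cite{GP,Ma,Da,CM}. Here the frequencies in $x$ must also be matched, and no continued fraction algorithm is available.

The lower bound comes from an iteration based on changes of the dependent variable, as in \cite{Mo88,SZ}. Its truncations follow the small divisors, in the spirit of \cite{Ru10,Po}. Each truncated problem is solved exactly, in a norm scaled by the current divisor, and this yields the sharp factor $2$.

The two bounds match at every finite scale. This lets us pass from complex to real parameters by the two-constants theorem and prove Theorem \ref{nec}.

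\section{Notations}

Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $d$. For $n=(m,k)\in\Z^d\times\Z$, let $\hat f_n$ be the coefficient of $e^{i(m\cdot x+k\theta)}$ in $f$, let $\langle f\rangle=\hat f_0$, and let $\xi_n=m+k\alpha$. Then $\xi_n\neq0$ for $n\neq0$. We write $\dv X=\sum_i\nabla_iX_i$ and $\Delta_\alpha=\dv\nabla$, which has symbol $-|\xi_n|^2$.

For a function $L(x,v,p)$, periodic in $(x,v)$, and for functions $w,y$ on $\T^{d+1}$, define
\begin{align*}
\E_L(w)&=L_v(x,\theta+w,\nabla w)-\dv\big[L_p(x,\theta+w,\nabla w)\big],\\
L^w(x,v,p)&=L\big(x,\,v+w(x,v),\,\nabla w(x,v)+(1+w_\theta(x,v))p\big),\\
w*y&=y+w(x,\theta+y),
\end{align*}
and put $e_L=\E_L(0)$, $H_L=L_{pp}$. If $L(x,v,p)=F(x,v,\alpha+p)$, the equation of a hull function $\theta+w$ is $\E_L(w)=0$. The following identities are proved in the appendix.

\begin{lem}\label{ident}
(i) $\langle(1+w_\theta)\E_L(w)\rangle=0$.

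\noindent(ii) $(L^w)^y=L^{w*y}$ and $\E_{L^w}(y)=(1+w_\theta(x,\theta+y))\,\E_L(w*y)$.

\noindent(iii) With $H=H_L$,
\begin{multline*}
\E_L(w)=e_L(x,\theta+w)-\dv\int_0^1H(x,\theta+w,t\nabla w)\nabla w\,dt\\
+\int_0^1(1-t)H_v(x,\theta+w,t\nabla w)\nabla w\cdot\nabla w\,dt .
\end{multline*}
\end{lem}

\section{Analysis of the Lindstedt series}\label{sec-lind}

In this section $\alpha\in[-\frac12,\frac12]^d$. For the integrand of Theorem \ref{radius}, the equation is
\begin{equation}\label{model}
\Delta_\alpha w=-\varepsilon g(x)\sin(\theta+w).
\end{equation}
It has a unique formal solution $w=\sum_{l\geq1}\varepsilon^lw_l$ with $\langle w_l\rangle=0$, called the Lindstedt series. Indeed, Lemma \ref{ident}(i) shows that the right-hand side has zero mean at each order. By induction, $w_l$ is a trigonometric polynomial of degree at most $l$ in $\theta$. We define $\rho(\alpha)$ as the radius of convergence of $\sum_l\varepsilon^l\sup|w_l|$.

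Let $\phi=\sum_{k\geq1}\sum_m\phi_{(m,k)}e^{i(m\cdot x+k\theta)}$ be the formal solution of
\begin{equation}\label{top}
-\Delta_\alpha\phi=\psi,\qquad\psi=g(x)e^{i\theta}e^\phi .
\end{equation}
This is a recursion in $k$, and $\psi_n=|\xi_n|^2\phi_n$. Keeping only the terms of degree $k$ in $\theta$ at order $\varepsilon^k$ in \eqref{model}, we get
\begin{equation}\label{topcoef}
(\widehat{w_k})_n=-i2^{-k}\phi_n\qquad\text{for }n=(m,k).
\end{equation}
The Fourier coefficients of $g$ are nonnegative, so all $\phi_n$ and $\psi_n$ are nonnegative.

For $k\geq0$, let $n_k=(m_k,k)$ be the index with $\xi_{n_k}\in[-\frac12,\frac12)^d$. Put $a_0=1$ and $a_k=\phi_{n_k}$ for $k\geq1$.

\begin{lem}\label{mult}
(i) There is $c\in(0,1)$ such that for all $k,l\geq0$,
$$a_{k+l+1}\geq\frac{c\,a_ka_l}{\|(k+l+1)\alpha\|^2}\geq c\,a_ka_l.$$
(ii) For all $n=(m,k)$ with $k\geq1$ and all $h\geq0$, $\phi_{2^hn}\geq(\phi_n/8)^{2^h}$.
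\end{lem}

\dem (i) The integer vector
$$m=m_{k+l+1}-m_k-m_l=\xi_{n_{k+l+1}}-\xi_{n_k}-\xi_{n_l}-\alpha$$
has its components in $(-2,2)$, so $\hat g_m\geq2^{-d}$. The coefficient of index $n_k+n_l$ of $e^\phi$ is at least $\frac12a_ka_l$. Thus $\psi_{n_{k+l+1}}\geq2^{-d-1}a_ka_l$. It remains to divide by $|\xi_{n_{k+l+1}}|^2\leq d\|(k+l+1)\alpha\|^2$.

(ii) As in \cite{Da} and \cite[Section 3]{CM}, we differentiate the exponential: $\psi_\theta=i\psi+\psi\phi_\theta$. This gives
$$(k-1)\psi_n=\sum_{n'+n''=n}k'\phi_{n'}\psi_{n''}.$$
At the index $2n$, the single term $n'=n''=n$ yields $4(2k-1)|\xi_n|^2\phi_{2n}\geq k|\xi_n|^2\phi_n^2$. Hence $\phi_{2n}/8\geq(\phi_n/8)^2$, and we iterate. $\Box$

\section{The Brjuno sum of the slope}

Let $1=q_0<q_1<\dots$ consist of $1$ and the integers at which $\delta(t)$ drops. These are the denominators of the best simultaneous approximations of $\alpha$. Put
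$$\delta_j=\|q_j\alpha\|,\qquad\Lambda_j=\log\frac1{\delta_j},\qquad B_j=\Lambda_0+\sum_{i=1}^j\frac{\Lambda_i-\Lambda_{i-1}}{q_i}.$$
Then $B_j$ increases to $B(\alpha)$. Part (ii) below is a form of Lagarias's growth estimate \cite{La}.

\begin{lem}\label{arith}
(i) $B_j\leq\Lambda_j\leq\log(2q_{j+1})$.

\noindent(ii) Each interval $[T,2T)$ contains at most $2^d$ of the $q_j$. In particular $\sum_jq_j^{-1/2}\log(2q_j)\leq C$.

\noindent(iii) If $B(\alpha)=\infty$, then $q_{j+1}\geq q_j^2$ for infinitely many $j$, and $B(Q\alpha-m)=\infty$ for all integers $Q\geq1$ and all $m\in\Z^d$.
\end{lem}

\dem (i) The first inequality is clear. Choose $p_j\in\Z^d$ with $|q_j\alpha-p_j|_\infty=\delta_j$. Since $\delta_{j+1}<\delta_j$, we have $p_j/q_j\neq p_{j+1}/q_{j+1}$. Therefore $1\leq|q_{j+1}p_j-q_jp_{j+1}|_\infty\leq2q_{j+1}\delta_j$.

(ii) Otherwise there are $q_i<q_j$ in $[T,2T)$ such that $q_i\alpha-p_i$ and $q_j\alpha-p_j$ lie in the same closed orthant. Then $\|(q_j-q_i)\alpha\|\leq\delta_i$ and $1\leq q_j-q_i<q_i$, which contradicts the definition of $q_i$.

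(iii) By (i), $B_j-B_{j-1}\leq\log(2q_{j+1})/q_j$. By (ii), this is summable if $q_{j+1}<q_j^2$ for all large $j$. Finally $\|kQ\alpha\|\leq Q\|k\alpha\|$, so $B(Q\alpha-m)\geq B(\alpha)-\log Q$. $\Box$

\section{An upper bound on the radius of convergence}

\begin{prop}\label{lower}
There is $C_1=C_1(d)$ such that for all $\alpha\in[-\frac12,\frac12]^d$ and all $j\geq0$,
$$\log a_{q_j}\geq(2B_j-C_1)q_j.$$
\end{prop}

\dem Let $D_j=\max(0,\,2B_j-q_j^{-1}\log a_{q_j})$. Lemma \ref{mult}(i) gives $a_1\geq c\delta_0^{-2}$, so $D_0\leq C$.

Let $j\geq1$ and $k=q_j$. Let $i<j$ be the largest index with $q_i\leq\sqrt k$. Let $h\geq0$ be the smallest integer such that $2^{h+1}q_i>\sqrt k$ or $2^h\delta_i\geq\frac14$, and put $\ell=2^hq_i$. Then
$$\ell\leq\sqrt k,\qquad n_\ell=2^hn_{q_i},\qquad\frac k\ell\leq2\sqrt k+\frac{4k\delta_i}{q_i}.$$
By Lemma \ref{mult}(ii),
$$\log a_\ell\geq\ell\,(2B_i-D_i-3/q_i).$$

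Write $k-1=p(\ell+1)+r$ with $0\leq r\leq\ell$, and let $b=p+r+1=k-p\ell$. Then $b\leq4\sqrt k+4k\delta_i/q_i$. We apply Lemma \ref{mult}(i) $p$ times with $l=\ell$, and then $r+1$ times with $l=0$, keeping the divisor at the last step. This gives $a_k\geq c^b\delta_j^{-2}a_\ell^p$, so
$$\log a_k\geq2\Lambda_j+k(2B_i-D_i-3/q_i)-b(2B_i+C).$$
We have $B_i\leq\Lambda_i\leq\log(2k)$ and $\delta_i(1+\Lambda_i)\leq1$. Therefore
$$b(2B_i+C)\leq C\sqrt k\log(2k)+Ck/q_i.$$
Moreover $q_l>\sqrt k$ for $l>i$, so
$$B_j-B_i\leq\frac{\Lambda_{j-1}}{\sqrt k}+\frac{\Lambda_j}k\leq\frac{\log(2k)}{\sqrt k}+\frac{\Lambda_j}k.$$
Combining the last three inequalities,
$$D_j\leq D_i+\frac C{q_i}+\frac{C\log(2q_j)}{\sqrt{q_j}}.$$
We iterate this down to the index $0$. By Lemma \ref{arith}(ii), the errors have a sum bounded in terms of $d$. $\Box$

\bigskip\noindent
By \eqref{topcoef},
$$\rho(\alpha)^{-1}\geq\tfrac12\limsup_ja_{q_j}^{1/q_j}\geq\tfrac12e^{2B(\alpha)-C_1}.$$
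This is the upper bound of Theorem \ref{radius}.

\section{A lower bound on the radius of convergence}

This section proves Theorem \ref{suff} together with the lower bound of Theorem \ref{radius}.

\subsection{Norms}

Fix $\sigma>0$ and $\delta\in(0,1]$, and let $\mu(n)=1+|\xi_n|/\delta$. For $s\geq0$ and $\iota\in\{-1,0,1\}$, put
$$\|f\|_{s,\iota}=c_0\Big(\sum_{n=(m,k)}|\hat f_n|^2(1+|n|)^{2d+2}e^{2\sigma|m|_1+2s|k|}\mu(n)^{2\iota}\Big)^{1/2}.$$
For vectors and matrices we add the norms of the entries. The Sobolev space $H^{d+1}(\T^{d+1})$ is an algebra, and $\mu(n+n')^{\pm1}\leq\mu(n)^{\pm1}\mu(n')$. So we can choose $c_0=c_0(d)\geq1$ such that $\|f\|_{s,0}$ bounds $|f|$ on $|\im x_i|\leq\sigma$, $|\im\theta|\leq s$, and
$$\|fh\|_{s,\iota}\leq\|f\|_{s,\iota}\|h\|_{s,|\iota|}.$$
We also have
\begin{gather*}
\|\nabla_iw\|_{s,0}\leq\delta\|w\|_{s,1},\qquad\|\dv X\|_{s,-1}\leq\delta\|X\|_{s,0},\\
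\|\partial_\theta^lf\|_{s-\tau,\iota}\leq l!\,\tau^{-l}\|f\|_{s,\iota}.
\end{gather*}
By Taylor's formula, if $\|w\|_{s-\tau,|\iota|}\leq\tau/2$, then
\begin{equation}\label{comp}
\|f(x,\theta+w)-f\|_{s-\tau,\iota}\leq2\tau^{-1}\|w\|_{s-\tau,|\iota|}\|f\|_{s,\iota}.
\end{equation}

Let $D(s,R)=\{|\im x_i|<\sigma,\ |\im v|<s,\ |p_i|<R\}$. For $H=\sum_\beta H_\beta(x,v)p^\beta$, put $\tn H_{s,R}=\sum_\beta\|H_\beta\|_{s,0}R^{|\beta|}$. Let $\Pi_N$ be the projection on the modes $n\neq0$ with $|k|<N$. If $\delta\leq\delta(N-1)$, these modes satisfy $|\xi_n|\geq\delta$, and hence
\begin{equation}\label{mu}
\mu(n)\leq2|\xi_n|/\delta.
\end{equation}

Let $K\geq1$. We call a matrix $A(x,\theta)$ \emph{$(K,\bar s)$-regular} if $\|A\|_{\bar s,0}\leq K$ and the following holds for all $s\leq\bar s$, $N\geq2$ and $\delta\leq\delta(N-1)$. The operator $\mathcal L=-\Pi_N\dv(A\nabla\,\cdot\,)$ is invertible on the range of $\Pi_N$, and
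$$\|\mathcal L^{-1}f\|_{s,1}\leq K\delta^{-2}\|f\|_{s,-1}.$$
By \eqref{mu}, the identity matrix is $(K,\bar s)$-regular for all $\sigma$ and $\bar s$, with $K=K(d)$. The next lemma is proved in the appendix.

\begin{lem}\label{linear}
Let $A$ be holomorphic and bounded on $|\im x_i|,|\im\theta|<2\sigma$. Assume that $\operatorname{Re}(Az\cdot\bar z)\geq\lambda|z|^2$ there, for some $\lambda>0$. Then $A$ is $(K,\sigma)$-regular for some $K$.
\end{lem}

\subsection{The truncated problem}

\begin{lem}\label{step}
Let $A$ be $(K,\bar s)$-regular and $0<R_0\leq1$. There exist $\kappa\in(0,1]$, depending only on $d,K$, and $\eta_*>0$, $C_2\geq1$, depending only on $d,K,R_0$, with the following property.

Let $N\geq2$, $\tau=1/(4N^2)$, $\delta\leq\delta(N-1)$, $2\tau<s\leq\bar s$ and $R_0/2\leq R\leq R_0$. Let $L$ be holomorphic on $D(s,R)$, with
$$\tn{H_L-A}_{s,R}\leq\kappa,\qquad\|e_L\|_{s,-1}\leq\eta\delta^2,\qquad0<\eta\leq\eta_*N^{-3}.$$
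Put $s'=s-2\tau$ and $R'=(1-\tau)R$. Then there exists $w=\Pi_Nw$ such that:
\begin{enumerate}
\item[(a)] $\|w\|_{s',1}\leq C_2\eta$;
\item[(b)] $\E_L(w)$ has only modes with $|k|\geq N$, and $\|\E_L(w)\|_{s',-1}\leq C_2\eta\delta^2$;
\item[(c)] $L^w$ is holomorphic on $D(s',R')$, and $\tn{H_{L^w}-H_L}_{s',R'}\leq C_2N^3\eta$.
\end{enumerate}
The function $w$ depends holomorphically on parameters. It is real if $L$ and $A$ are real.
\end{lem}

\dem Let $\|w\|_{s',1}<b$, where $b\leq\min(\tau,R)/2$. By \eqref{comp}, for $0\leq t\leq1$,
\begin{gather*}
\|e_L(x,\theta+w)\|_{s',-1}\leq2\eta\delta^2,\qquad\|\partial_vH_L(x,\theta+w,t\nabla w)\|_{s',0}\leq4K/\tau,\\
\|H_L(x,\theta+w,t\nabla w)-A\|_{s',0}\leq2\kappa+2Kb/\tau .
\end{gather*}
Since $\|\nabla w\|_{s',0}\leq d\delta b$, Lemma \ref{ident}(iii) gives
\begin{equation}\label{nonlin}
\|\E_L(w)+\dv(A\nabla w)\|_{s',-1}\leq C\delta^2(\eta+\kappa b+Kb^2/\tau).
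\end{equation}
The equation $\Pi_N\E_L(w)=0$ is the fixed point equation of
$$\mathcal T(w)=-\mathcal L^{-1}\Pi_N\big[\E_L(w)+\dv(A\nabla w)\big].$$
Take $\kappa=1/(12CK)$ and $b=12CK\eta$, with $C\geq1$ as in \eqref{nonlin}. If $\eta_*$ is small, $\mathcal T$ maps the ball of radius $b$ holomorphically into the closed ball of radius $b/4$. By Cauchy's inequality, it is a contraction of the closed ball of radius $b/2$. Let $w$ be its unique fixed point there. This proves (a) and the last two assertions.

The estimate in (b) follows from \eqref{nonlin}. Since $w_\theta$ lies in the range of $\Pi_N$, Lemma \ref{ident}(i) gives $\langle\E_L(w)\rangle=-\langle w_\theta\E_L(w)\rangle=0$. So only modes with $|k|\geq N$ remain.

For (c), we use
$$H_{L^w}=(1+w_\theta)^2H_L\big(x,v+w,\nabla w+(1+w_\theta)p\big).$$
Let $\zeta=2Nb$. Then $\|\nabla_iw\|_{s',0}+R'\|w_\theta\|_{s',0}\leq\zeta$, and $\zeta\leq\tau R/2$ if $\eta_*$ is small. So the substitution maps $D(s',R')$ into $D(s-\tau,(1-\tau/2)R)$. It changes the monomial $p^\beta$ by at most
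$$(R'+\zeta)^{|\beta|}-R'^{|\beta|}\leq\frac{2\zeta}{\tau R}R^{|\beta|}.$$
The substitution in $v$ contributes $O(Kb/\tau)$ by \eqref{comp}, and the factor $(1+w_\theta)^2$ contributes $O(KNb)$. All three contributions are $O(N^3\eta)$. $\Box$

\subsection{The iteration}

Let $1=t_0<t_1=2<t_2<\dots$ list the $q_j$ together with the powers of $2$. Then $\delta(t)$ is constant on $[t_\nu,t_{\nu+1})$ and $t_{\nu+1}\leq2t_\nu$. By Lemma \ref{arith}(ii), $\sum_\nu1/t_\nu\leq C$. We decrease $\eta_*$ so that $C_2\eta_*\leq\min(\kappa/2,1/20)$, and put $C_3=1+\log(64C_2)$. At step $\nu$, the norms are taken with $\delta=\delta(t_\nu)$.

\begin{prop}\label{iter}
Let $A$ be $(K,\bar s)$-regular, and let $L$ be holomorphic on $D(\bar s,R_0)$. Assume that for some $\nu_0\geq0$ and $0<\eta\leq\eta_*$,
\begin{equation}\label{start}
\tn{H_L-A}_{\bar s,R_0}\leq\kappa/2,\qquad\|e_L\|_{\bar s,-1}\leq\eta\,t_{\nu_0+1}^{-5}\,\delta(t_{\nu_0})^2 .
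\end{equation}
Define $s_{\nu_0}=\bar s$ and
\begin{equation}\label{loss}
s_{\nu+1}=s_\nu-\frac{2\log\big(\delta(t_\nu)/\delta(t_{\nu+1})\big)+C_3}{t_{\nu+1}}.
\end{equation}
For each $\nu\geq\nu_0$ with $s_\nu':=s_\nu-1/t_{\nu+1}>0$, there is a function $W_\nu$, holomorphic on $|\im x_i|<\sigma$, $|\im\theta|<s'_\nu$, such that
$$|W_\nu|\leq C_2\eta,\qquad|\partial_\theta W_\nu|\leq\tfrac1{10},\qquad e_{L^{W_\nu}}=f_\nu E_\nu.$$
Here $|f_\nu|\leq2$, $E_\nu$ has only modes with $|k|\geq t_{\nu+1}$, and $\|E_\nu\|_{s'_\nu,-1}\leq\delta(t_\nu)^2$.

If $s_\infty=\lim s_\nu>0$, then $W_\nu$ converges uniformly on $|\im x_i|<\sigma$, $|\im\theta|<s_\infty$ to a solution $W$ of $\E_L(W)=0$.
\end{prop}

\dem Put $L_{\nu_0}=L$ and $\eta_\nu=\eta t_{\nu+1}^{-5}$. At step $\nu$ we apply Lemma \ref{step} to $L_\nu$, with $N=t_{\nu+1}$, $\delta=\delta(t_\nu)$, $s=s_\nu$ and $\eta_\nu$ in place of $\eta$. This gives $w_\nu$. We set
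$$E_\nu=\E_{L_\nu}(w_\nu),\qquad f_\nu=1+\partial_\theta w_\nu,\qquad L_{\nu+1}=L_\nu^{w_\nu}.$$

We check that the hypotheses propagate. Since $\sum_\nu t_{\nu+1}^{-2}<1$, the radius in $p$ stays above $R_0/2$, and the Hessian moves by at most $C_2\eta\leq\kappa/2$ in total. By Lemma \ref{ident}(ii), $e_{L_{\nu+1}}=f_\nu E_\nu$. Decreasing $\delta$ only decreases the norms $\|\cdot\|_{s,-1}$. So (b) and \eqref{loss} give, when $s_{\nu+1}>0$,
$$\|e_{L_{\nu+1}}\|_{s_{\nu+1},-1}\leq2C_2\eta_\nu\delta(t_\nu)^2e^{-N(s_\nu-2\tau-s_{\nu+1})}\leq\frac{\eta_\nu}{32}\delta(t_{\nu+1})^2.$$
Since $\eta_\nu/32\leq\eta_{\nu+1}$, the induction continues.

Let $W_\nu=w_{\nu_0}*\dots*w_\nu$, so that $L_{\nu+1}=L^{W_\nu}$. The sums $\sum_\nu\sup|w_\nu|$ and $\sum_\nu\sup|\partial_\theta w_\nu|$ are at most $C_2\eta\leq1/20$. The chain rule gives the bounds on $W_\nu$, and $|W_\nu-W_{\nu-1}|\leq2\sup|w_\nu|$. On the real torus,
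\begin{equation}\label{realerr}
|E_\nu|\leq\sum_{|k|\geq t_{\nu+1}}\ \sum_m(1+|\xi_n|)e^{-\sigma|m|_1-s'_\nu|k|}.
\end{equation}
If $s_\infty>0$, this tends to $0$. For real $(x,\theta)$, the points $(x,\theta+W_\nu,\nabla W_\nu)$ stay in a compact subset of $D(\bar s,R_0)$, by the proof of (c). So we may pass to the limit in $(1+\partial_\theta W_\nu)\E_L(W_\nu)=f_\nu E_\nu$. $\Box$

\subsection{Proof of Theorem \ref{suff}}

Let $L(x,v,p)=F(x,U^*,\nabla U^*+U^*_\theta p)$, where $U^*$ is evaluated at $(x,v)$. Define $L^*$ in the same way from $F^*$. Then $e_{L^*}=0$, and $A=H_{L^*}(x,v,0)$ is positive definite on the real torus. We make the following choices, in this order.

First take $\sigma=\bar s$ so small that Lemma \ref{linear} applies to $A$, and that $L$ is defined for $|\im x_i|,|\im v|<2\sigma$ and small $p$. This fixes $K$ and $\kappa$. Next take $R_0$ so small that $\tn{H_{L^*}-A}_{\bar s,R_0}\leq\kappa/4$. Finally, since $B(\alpha)<\infty$, the losses in \eqref{loss} are summable, and we take $\nu_0$ so large that $s_\infty\geq\bar s/2$.

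By Cauchy's inequalities, \eqref{start} holds with $\eta$ a constant multiple of $\sup_{\mathcal D}|F-F^*|$, provided this quantity is small. Proposition \ref{iter} gives $W$. By Lemma \ref{ident}(ii), $U=U^*(x,\theta+W)$ is the required hull function. $\Box$

\subsection{Application to the trigonometric potential}

Let $\alpha\in[-\frac12,\frac12]^d$ and
$$L=\tfrac12|\alpha+p|^2+\tfrac12g(x)(\varepsilon_+e^{iv}+\varepsilon_-e^{-iv}).$$
Equation \eqref{model} corresponds to $\varepsilon_+=\varepsilon_-=\varepsilon$. We take $A=I$, $\sigma=R_0=1$ and $\nu_0=0$, so all constants depend only on $d$.

\begin{lem}\label{trunc}
There is $c_1=c_1(d)>0$ with the following property. For each $j$, there is a function $W$, holomorphic in
$$|\varepsilon_\pm|<\rho_j:=c_1e^{-2B_j},\qquad|\im x_i|<1,\qquad|\im\theta|<2,$$
and real for real $\varepsilon_+=\varepsilon_-$, such that:
\begin{enumerate}
\item[(a)] $|W|\leq\frac1{10}$ and $|W_\theta|\leq\frac1{10}$;
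\item[(b)] $|e_{L^W}|\leq Ce^{-q_{j+1}}$ on the real torus;
\item[(c)] if $\varepsilon_\pm=\varepsilon$ and $n=(m,k)$ with $1\leq k<q_{j+1}$, then
$$\hat W_n=\varepsilon^k(-i2^{-k}\phi_n+O(\varepsilon)).$$
\end{enumerate}
\end{lem}

\dem For $t_\nu<q_{j+1}$, \eqref{loss} gives $s_\nu\geq\bar s-2(B_j-\Lambda_0)-C$. Choose $\bar s=2(B_j-\Lambda_0)+C+3$, so that these $s_\nu$ are at least $3$. We have $\|e_L\|_{\bar s,-1}\leq Ce^{\bar s}\max|\varepsilon_\pm|$ and $\delta(t_0)^2=e^{-2\Lambda_0}$. So \eqref{start} holds with $\eta=\eta_*$ for $|\varepsilon_\pm|<\rho_j$, if $c_1$ is small. Let $W=W_\nu$, where $t_{\nu+1}=q_{j+1}$. Then (a) holds, and (b) follows from \eqref{realerr}.

A real translation $v\mapsto v+\beta$ acts on $L$ by $\varepsilon_\pm\mapsto e^{\pm i\beta}\varepsilon_\pm$. It preserves the norms and $A$, so it commutes with the construction, by uniqueness of the fixed points. Hence the coefficient of $\varepsilon_+^a\varepsilon_-^b$, in $W$ and in $E_\nu$, contains only modes with $k=a-b$. In particular $\hat W_n$ is $\varepsilon_+^k$ times a holomorphic function of $\varepsilon_+\varepsilon_-$.

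Now let $\varepsilon_-=0$. Then $E_\nu=O(\varepsilon_+^{q_{j+1}})$, and therefore $\E_L(W)=O(\varepsilon_+^{q_{j+1}})$. Also $W=0$ when $\varepsilon_+=0$. So, below order $q_{j+1}$, the Taylor coefficients of $iW$ in $\varepsilon_+/2$ satisfy the recursion \eqref{top}. This proves (c). $\Box$

\bigskip\noindent
If $B(\alpha)<\infty$, the same choice of $\bar s$, with $B(\alpha)$ in place of $B_j$, gives $s_\infty\geq3$. We obtain a solution $W$ of \eqref{model} which is holomorphic for $|\varepsilon|<c_1e^{-2B(\alpha)}$, vanishes at $\varepsilon=0$, and satisfies $|W|\leq\frac1{10}$. The function $W(x,\theta-\langle W\rangle)-\langle W\rangle$ is a bounded solution with zero mean, so its Taylor series is the Lindstedt series. Hence $\rho(\alpha)\geq c_1e^{-2B(\alpha)}$, and Theorem \ref{radius} is proved.

\section{Real perturbations}

We use an energy identity to compare two real functions. Let $L=\frac12|\alpha+p|^2+V(x,v)$ be real, let $W$ be real, and put $a=(1+W_\theta)^2$. Then $H_{L^W}=aI$. Suppose that $y$ is real and $\E_L(W*y)=0$. By Lemma \ref{ident}(ii) and (iii),
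$$e_{L^W}(x,\theta+y)-\dv\big(a(x,\theta+y)\nabla y\big)+\tfrac12a_\theta(x,\theta+y)|\nabla y|^2=0.$$
Multiplying by $e^{\lambda y}$ and integrating, we get for every $\lambda\in\R$
\begin{equation}\label{energy}
\big\langle(\lambda a+\tfrac12a_\theta)(x,\theta+y)\,|\nabla y|^2e^{\lambda y}\big\rangle=-\big\langle e_{L^W}(x,\theta+y)\,e^{\lambda y}\big\rangle .
\end{equation}

For $0<\sigma\leq1$ and $S\geq2$, let $\Omega_t=\{|\im x_i|<t\sigma,\ |\im\theta|<tS\}$. The next lemma is an a priori bound, proved by Borel's growth argument.

\begin{lem}\label{apriori}
Let $\alpha\in[-\frac12,\frac12]^d$ and $0<\varepsilon\leq\frac12$. Let $w$ be a real solution of \eqref{model}, holomorphic on $\Omega_1$, with $\langle w\rangle=0$. Then $|w|\leq C\log(1/\varepsilon)$ on $\Omega_{1/2}$, where $C$ depends only on $d,\sigma,S$.
\end{lem}

\dem Constants here depend on $d,\sigma,S$. Let $M(t)=\sup_{\Omega_t}|\im w|$. The derivatives of a holomorphic function are controlled by its imaginary part, so $|\Delta_\alpha w|\leq CM(t')(t'-t)^{-2}$ on $\Omega_t$, for $t<t'<1$. On $\Omega_1$ we have $|g|\geq(2-\cosh1)^d>0$, and $|\sin z|\geq\sinh|\im z|$ for all $z$. Hence \eqref{model} gives
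$$\varepsilon e^{M(t)}\leq C(1+M(t'))(t'-t)^{-2}.$$
Let $M_l=M(\frac78-2^{-l-3})$. Then $1+M_{l+1}\geq c\,\varepsilon4^{-l}e^{M_l}$.

Suppose that $M_0\geq2\log(1/\varepsilon)$ and that $M_0$ exceeds a large constant. If $M_l\geq M_0+4l$, then $1+M_{l+1}\geq ce^{M_l/2}\geq M_l+5$. By induction $M_l\to\infty$, which contradicts $M(\frac78)<\infty$.

Therefore $M(\frac34)\leq C\log(1/\varepsilon)$. This bounds the gradient of $w$ on $\Omega_{1/2}$. Since $w$ vanishes at some real point, the lemma follows. $\Box$

\begin{prop}\label{nosol}
There is $S=S(d)\geq2$ with the following property. Let $\alpha\in[-\frac12,\frac12]^d$ with $B(\alpha)=\infty$, and let $0<\sigma\leq1$. Then, for a sequence of positive $\varepsilon$ tending to $0$, equation \eqref{model} has no real solution holomorphic on $\Omega_1$.
\end{prop}

\dem By Lemma \ref{arith}(iii), there are arbitrarily large $j$ with $N:=q_{j+1}\geq q_j^2$. For such a $j$, choose $h\geq0$ so that $k=2^hq_j$ satisfies $\frac12\sqrt N<k\leq\sqrt N$, and let $n=2^hn_{q_j}$. Let $W$ be given by Lemma \ref{trunc}, with $\varepsilon_\pm=\varepsilon$.

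\medskip\noindent\emph{Choice of a real parameter.} By Lemma \ref{trunc} and Schwarz's lemma, the function $G(z)=z^{-k}\hat W_n(\rho_jz)$ is holomorphic and bounded by $1$ in the unit disc. Proposition \ref{lower} and Lemma \ref{mult}(ii) give
$$|G(0)|=(\rho_j/2)^k\phi_n\geq e^{-Ck}.$$
Let $\omega>0$ be the harmonic measure at $0$ of the segment $[\frac14,\frac12]$, in the disc slit along this segment. The two-constants theorem gives $|G(0)|\leq(\max_{[1/4,1/2]}|G|)^\omega$. So there is a real $\varepsilon\in[\rho_j/4,\rho_j/2]$ such that
\begin{equation}\label{big}
|\hat W_n|\geq e^{-C_4k},\qquad C_4=C_4(d)>0.
\end{equation}
We fix this $\varepsilon$ and put $S=2C_4+2$. Then $\varepsilon\to0$ as $j\to\infty$. By Lemma \ref{arith}(i), $\log(1/\varepsilon)\leq C\log N$.

From now on, constants may depend on $\sigma$. Suppose that $w$ is a real solution, holomorphic on $\Omega_1$. After a real translation, $\langle w\rangle=0$. Lemma \ref{apriori} gives $|w|\leq M:=C\log N$ on $\Omega_{1/2}$, so
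\begin{equation}\label{small}
|\hat w_n|\leq Me^{-(C_4+1)k}.
\end{equation}

\noindent\emph{Comparison of $w$ and $W$.} By Lemma \ref{trunc}(a), for real $x$ the map $v\mapsto v+W(x,v)$ has a holomorphic inverse on the strip of width $1$, within $\frac1{10}$ of the identity. For real $x$ and $|\im\theta|\leq c/M$, we have $|\im(\theta+w)|<1$. So we can write $w=W*y$, where $y$ is real on the real torus. It is holomorphic and bounded by $M+1$ for $|\im\theta|\leq c/M$. By Parseval's identity on the two boundary lines,
$$\sum_{n'=(m',k'),\ |k'|\geq N}|\hat y_{n'}|^2\leq2(M+1)^2e^{-2cN/M}.$$

On the real torus, Lemma \ref{trunc}(a) and Cauchy's inequality give $a+\frac12a_\theta\geq\frac12$. So \eqref{energy} with $\lambda=1$ and Lemma \ref{trunc}(b) yield
$$\langle|\nabla y|^2\rangle\leq Ce^{2M}e^{-N}\leq N^Ce^{-N}.$$
For $n'\neq0$ with $|k'|<N$, we have $|\xi_{n'}|\geq\delta_j\geq1/(2N)$. Combining the low and the high modes, we get for large $j$
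$$\|y-y_0\|_{L^2}\leq e^{-N^{2/3}},\qquad y_0=\langle y\rangle\in\R,$$
where the measure is normalized.

It follows that $w$ differs from $y_0+W(x,\theta+y_0)$ by at most $2e^{-N^{2/3}}$ in $L^2$. Since $k\leq\sqrt N$, \eqref{big} gives $|\hat w_n|\geq\frac12e^{-C_4k}$ for large $j$. Comparing with \eqref{small}, we obtain $\frac12\leq Ce^{-\sqrt N/2}\log N$. This is false for large $j$. $\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{nec}:} Choose an integer $Q\geq2S/s$, and $m\in\Z^d$ such that $\alpha'=Q\alpha-m\in[-\frac12,\frac12]^d$. By Lemma \ref{arith}(iii), $B(\alpha')=\infty$. Choose $0<\sigma\leq\min(1,s)$ with $|m|_1\sigma\leq S$. Let $(\varepsilon_j)$ be the sequence given by Proposition \ref{nosol} for $\alpha'$ and $\sigma$, and let
$$V(x,u)=Q^{-2}g(x)\cos(Qu-m\cdot x).$$
Suppose that $\theta+w$ is a hull function of slope $\alpha$ and width $s$ for $\frac12|p|^2+\varepsilon_jV$.

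We first show that $w$ has period $2\pi/Q$ in $\theta$. The function $\tilde w=w(x,\theta+2\pi/Q)$ solves the same equation. Since $1+w_\theta>0$, we can write $\tilde w=w*y$. Apply \eqref{energy} with $W=w$ and $\lambda$ large. The right-hand side vanishes, so $\nabla y=0$, and $y$ is constant because $\xi_n\neq0$ for $n\neq0$. Since $\langle\tilde w\rangle=\langle w\rangle$, this constant is $0$.

Consequently
$$w'(x,\theta')=Q\,w\big(x,(\theta'+m\cdot x)/Q\big)$$
is well defined on $\T^{d+1}$. It is real, it is holomorphic on $\Omega_1$, and it solves \eqref{model} with slope $\alpha'$ and $\varepsilon=\varepsilon_j$. This contradicts Proposition \ref{nosol}. $\Box$

\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{ident}:} (i) With $L$ and $L_p$ evaluated at $(x,\theta+w,\nabla w)$,
$$(1+w_\theta)\E_L(w)=\partial_\theta[L]-\dv[(1+w_\theta)L_p],$$
which has zero mean.

(ii) The first identity is the chain rule. At $p=0$ it gives
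$$\langle L^w(x,\theta+y,\nabla y)\rangle=\langle L(x,\theta+w*y,\nabla(w*y))\rangle.$$
A variation $h$ of $y$ produces the variation $(1+w_\theta(x,\theta+y))h$ of $w*y$. Equating first variations gives the second identity.

(iii) Write
$$L=L(x,v,0)+b(x,v)\cdot p+\int_0^1(1-t)H(x,v,tp)p\cdot p\,dt.$$
We have $\dv[b(x,\theta+w)]=(\dv b)(x,\theta+w)+b_v(x,\theta+w)\cdot\nabla w$. So the first two terms contribute $(L_v(\cdot,\cdot,0)-\dv b)(x,\theta+w)=e_L(x,\theta+w)$. The last term has $p$-derivative $\int_0^1H(x,v,tp)p\,dt$, and it gives the two integrals. $\Box$

\bigskip
\noindent\textbf{Proof of Lemma \ref{linear}:} Let $P$ act on vector fields as the orthogonal projection on $\mathbb C\xi_n$ at each mode $n$ kept by $\Pi_N$, and as $0$ at the other modes. The equation $\mathcal Lw=f$ is equivalent to
$$P(AX)=Y,\qquad X=\nabla w\in\operatorname{range}P,\qquad Y=\nabla(-\Delta_\alpha)^{-1}f.$$
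By \eqref{mu}, $\|Y\|_{s,0}\leq C\delta^{-1}\|f\|_{s,-1}$ and $\|w\|_{s,1}\leq C\delta^{-1}\|X\|_{s,0}$. It is therefore enough to invert $PA$ on the range of $P$ in the norm $\|\cdot\|_{s,0}$, uniformly in $N$ and $s\leq\sigma$.

Choose $b>0$ so small that the matrix $I-bA$ has operator norm at most some $\vartheta<1$ at every point. For $z\in\{\pm\sigma\}^d\times\{\pm s\}$ and $\epsilon\geq0$, consider the $\ell^2$ norm of the Fourier coefficients with weight $e^{z\cdot n}(1+\epsilon|n|)^{d+1}$. In each of these norms, $\|P\|\leq1$.

For $\epsilon=0$ this is the $L^2$ norm on a shifted torus, so multiplication by $I-bA$ has norm at most $\vartheta$. For $\epsilon>0$, the ratio $(1+\epsilon|n|)^{d+1}/(1+\epsilon|n'|)^{d+1}$ differs from $1$ by at most $(1+\epsilon|n-n'|)^{d+1}-1$. So the multiplication has norm at most
$$\vartheta+b\sum_n|\hat A_n|\,e^{z\cdot n}\big((1+\epsilon|n|)^{d+1}-1\big).$$
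For some fixed $\epsilon>0$, this is at most $(1+\vartheta)/2$ for all $z$ and all $s\leq\sigma$. The Neumann series $X=b\sum_{l\geq0}(P(I-bA))^lY$ then converges in each of these $2^{d+1}$ norms, with uniform bounds, to the unique solution. Their sum is equivalent to $\|\cdot\|_{s,0}$, uniformly in $s$. $\Box$

\end{document}
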